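\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cnst}[thm]{Construction}
\newtheorem{obs}[thm]{Observation}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{No Matrix Stays Rigid over Long Words}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A matrix is rigid if it is not the sum of a low-rank matrix and a sparse one. Almost all matrices are rigid, and it is natural to expect that they remain so when every input symbol is a long word. Mittal and Raz conjectured this for vector words: if $A$ is rigid, then $A\otimes I_N$ should be block-rigid, with only a constant loss in the parameters.

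We disprove the conjecture over every field, and show that it fails for every highly rigid matrix. For each $\eta>0$ there are $\delta,C>0$ such that, for every large $n\times n$ matrix $A$ and every $N\ge n^C$, the rank of $A\otimes I_N$ can be reduced to $n^{1-\delta}N$ by changing $n^\eta$ blocks in each block row. The proof treats each output as a failed node of a storage code. Building on the repair by arithmetic progressions of Con and Tamo, we then show that rigidity also collapses over large prime fields, whose symbols have no linear parts. Every linear map on $\Fp^n$, for large $p$, can be computed in Valiant's common bits model with $n^{1-\delta}$ common symbols and $n^\eta$ probes per output. With linear common symbols, almost every $0/1$ matrix needs one of these two quantities to be $\Omega(n)$.
\end{abstract}

\tableofcontents

\section{Introduction}
Suppose that $n$ users wish to compute a linear map $x\mapsto Ax$, with user $i$ responsible for the $i$th output. Each user may probe a few input symbols. In addition, all users may read one short string, the \emph{advice}, which can depend on the entire input. Valiant \cite{Val77,Val92} showed that a circuit of linear size and logarithmic depth yields a solution to this task with short advice and few probes. Ruling out such solutions has since been a central approach to circuit lower bounds.

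If the advice is linear, the task is impossible exactly when $A$ is rigid, and a counting argument shows that almost every matrix is rigid. This argument regards a symbol as indivisible. In this paper we ask what happens when a symbol is long and the users may work with its parts.

\subsection{The setup and previous results}
We begin with the task itself, known as the \emph{common bits model}.

\begin{defi}
Let $\Lambda$ be a finite alphabet and $f:\Lambda^n\to\Lambda^n$. An \emph{$(r,s)$-scheme} for $f$ consists of sets $\Gamma_1,\ldots,\Gamma_n\subseteq[n]$ of size at most $s$ and a function $h$ on $\Lambda^n$ with at most $|\Lambda|^r$ values, such that $f_i(x)$ is determined by $h(x)$ and $(x_\nu)_{\nu\in\Gamma_i}$ for every $i$. We call $\Gamma=(\Gamma_1,\ldots,\Gamma_n)$ the \emph{pattern} of the scheme.
\end{defi}

The linear version of this notion for vector symbols was introduced by Mittal and Raz \cite{MR21}.

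\begin{defi}
View a matrix in $\F^{nN\times nN}$ as an $n\times n$ array of $N\times N$ blocks. It is \emph{$(r,s)$-block-rigid} if it cannot be written as $B+S$, where $B$ has rank at most $rN$ and $S$ has at most $s$ nonzero blocks in each block row. For $N=1$ we say that the matrix is \emph{$(r,s)$-rigid}.
\end{defi}

The matrix $A\otimes I_N$, whose $(i,\nu)$ block is $A_{i\nu}I_N$, applies $A$ to $N$ independent inputs. Mittal and Raz proposed that solving these $N$ copies together saves at most a constant factor.

\begin{conj}[\cite{MR21}]\label{conj}
There is a constant $c>0$ such that, if $A$ is $(r,s)$-rigid, then $A\otimes I_N$ is $(cr,cs)$-block-rigid for every $N$.
\end{conj}

The conjecture would give explicit block-rigid matrices: find a very small rigid matrix by exhaustive search, and take many copies of it. Mittal and Raz also showed that its analogue for general Boolean functions implies superlinear lower bounds for multitape Turing machines with advice.

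Several natural candidates have turned out not to be rigid. They include the Walsh--Hadamard matrices \cite{AW17}, matrices from group algebras \cite{DE19}, Fourier and circulant matrices \cite{DL20}, and Kronecker products of many small matrices \cite{Alm21,Kiv21}. All these results exploit the structure of the matrix, whereas in Conjecture \ref{conj} the matrix $A$ may be random.

The closest result that we know for arbitrary matrices is due to Alman and Vassilevska Williams \cite{AV26}. They preprocess a thin matrix product, in less time than it takes to write it down, so that any entry can be found faster than by an inner product. Their queries read precomputed encodings of the factors. Block rigidity is a more restrictive setting, since apart from advice that is shorter than the input, only raw input blocks may be read.

\subsection{Linear and nonlinear schemes}
A long word can also be a single element of a large prime field. Such a symbol has no linear parts, so a scheme for a rigid matrix has to use nonlinear advice. Jukna and Schnitger \cite{JS11} conjectured, over $\F_2$, that nonlinear functions do not substantially help in this model; see \cite{DGW19,Ko25} for discussions. Nonlinear advice is known to help when the pattern is prescribed, as in index coding \cite{LS09}. That does not answer the question for rigid matrices, which resist every pattern.

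A parallel situation arises in distributed storage. A failed node of a Reed--Solomon code over an extension field can be repaired from a small linear part of every other symbol \cite{GW17}. Over a prime field there are no such parts. Con and Tamo \cite{CT21} showed that arithmetic progressions can take their place, because a sum or a difference of progressions with a common step is not much longer than the progressions themselves. They obtained in this way nonlinear repair schemes that beat all linear ones.

We use both the repair problem and this method. Regard the inputs as the systematic nodes of a code, the advice as its parity nodes, and the $i$th output as a failed node. A good repair scheme recovers the output from the advice and a very short message from each input. What remains is to deliver these $n^2$ messages with few probes, and this task does not depend on $A$. Arithmetic progressions then carry the whole scheme over to $\Fp$.

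\subsection{Our contribution}
In what follows, $\eta>0$ is arbitrary, $\delta$ and $C$ are positive constants that depend only on $\eta$, and $n$ is large.
\begin{enumerate}
\item For every field $\F$, every $A\in\F^{n\times n}$ and every $N\ge n^C$, the matrix $A\otimes I_N$ is not $(n^{1-\delta},n^\eta)$-block-rigid (Theorem \ref{thm:main}). One pattern serves all matrices and all fields. Hence Conjecture \ref{conj} is false over every field (Corollary \ref{cor:false}).
\item If $\log p\ge n^{3n^2}$, then every linear map on $\Fp^n$ has an $(n^{1-\delta},n^\eta)$-scheme. For matrices with entries in $\{0,1\}$, words of polynomial length $\log p\ge n^C$ suffice (Theorem \ref{thm:prime}). Almost all of these matrices have no $(n/100,n/100)$-scheme with linear advice.
\item With exponentially long blocks, $2^{O(\sqrt{\log n}\log\log n)}$ probes suffice to reduce the rank to any constant fraction of its maximum (Corollary \ref{cor:long}).
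\end{enumerate}
All three results need long words. We make no claim about one copy of a map over $\F_2$, and we do not decide the version of Conjecture \ref{conj} for nonlinear functions.

\subsection{Organization of the paper}
Section \ref{sec:framework} reduces the problem to the design of a repair scheme. Section \ref{sec:construction} constructs the repair scheme and deduces the results on block rigidity. Section \ref{sec:prime} treats prime fields. The lower bounds that complete the separations are in Section \ref{sec:lower}. Section \ref{sec:connection} discusses the consequences for known approaches to lower bounds, and Section \ref{sec:conclusion} lists open problems.

\section{A general framework for reducing the rank}\label{sec:framework}
Logarithms are to base $2$, and $H_2$ is the binary entropy function. We write the input of $A\otimes I_N$ as $X=(X_1,\ldots,X_n)$ with $X_\nu\in\F^N$, and its outputs as $Y_i=\sum_\nu A_{i\nu}X_\nu$.

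\begin{defi}
A pattern $\Gamma$ is \emph{$(r,N)$-universal} if the following holds for every field $\F$ and every $A\in\F^{n\times n}$. There is a linear map $h$ with at most $rN$ output symbols, such that each $Y_i$ is a linear function of $h(X)$ and $(X_\nu)_{\nu\in\Gamma_i}$.
\end{defi}

\begin{obs}\label{obs}
Let $\Gamma$ be $(r,N)$-universal, with $|\Gamma_i|\le s$ for all $i$. Then no matrix $A\otimes I_N$ is $(r,s)$-block-rigid. Moreover, $\Gamma$ is $(2r,N')$-universal for every $N'\ge N$.
\end{obs}
\begin{proof}
By definition $(A\otimes I_N)X=Fh(X)+SX$ for some matrices $F$ and $S$, where the $(i,\nu)$ block of $S$ vanishes for $\nu\notin\Gamma_i$. The map $Fh$ has rank at most $rN$. For the second statement, pad the $N'$ copies with zeros and divide them into $\lceil N'/N\rceil\le 2N'/N$ groups of $N$ copies.
\end{proof}

We build universal patterns from the following object, in which every input talks to every user, but only briefly.

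\begin{defi}
A \emph{$(\rho,\beta)$-repair scheme} for $A$ with subpacketization $N$ consists of a linear map $\Phi$ on $(\F^N)^n$ with at most $\rho N$ output symbols, and linear maps $\mu_1,\ldots,\mu_n$ on $\F^N$ with at most $\beta N$ output symbols each. For every $i$, the output $Y_i$ must be a linear function of $\Phi(X)$ and $\mu_i(X_1),\ldots,\mu_i(X_n)$.
\end{defi}

To deliver the messages $\mu_i(X_\nu)$ we use the fact that translations of the Boolean cube are not rigid. Facts of this kind go back to \cite{PRS97,AW17,DE19}. We need a form that holds over every field, with one pattern for all translations. Its proof, which follows the factorization method of \cite{Alm21,Kiv21}, is in the Appendix.

\begin{lemma}\label{lem:shift}
Let $n=2^\ell$, $\tau>0$ and $z\in\{0,1\}^\ell$. Let $\Pi_z$ be the $n\times n$ matrix defined by $(\Pi_zQ)(i)=Q(i\oplus z)$. Over every field, $\Pi_z=B_z+S_z$, where $B_z$ has rank at most $12n^{1-2\tau^2}$, and $S_z(i,\nu)=0$ whenever the Hamming distance between $i$ and $\nu$ exceeds $6\tau\ell$.
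\end{lemma}

For $n=2^\ell$ and $0<\tau\le1/12$, identify $[n]$ with $\{0,1\}^\ell$. Let $\Gamma^\tau$ be the pattern whose $i$th set is the Hamming ball of radius $6\tau\ell$ around $i$. These sets have size at most $n^{H_2(6\tau)}$.

\begin{prop}\label{prop:deliver}
Let $n=2^\ell$ and $0<\tau\le 1/12$. Suppose that every $n\times n$ matrix over every field has a $(\rho,\beta)$-repair scheme with subpacketization $N$. Then $\Gamma^\tau$ is $(\rho+12\beta n^{2-2\tau^2},N)$-universal.
\end{prop}
\begin{proof}
Pad the maps $\mu_i$ with zeros to a common length. For each $z\in\{0,1\}^\ell$ put
\[
Q_z(\nu)=\mu_{\nu\oplus z}(X_\nu),
\]
and regard $Q_z$ as a matrix with $n$ rows and at most $\beta N$ columns. The advice consists of $\Phi(X)$ and, for every $z$, a linear description of $B_zQ_z$. By Lemma \ref{lem:shift}, each column of $B_zQ_z$ is described by at most $12n^{1-2\tau^2}$ symbols. The advice therefore has at most $\rho N+n\cdot\beta N\cdot12n^{1-2\tau^2}$ symbols.

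User $i$ computes $Q_z(\nu)$ for all $z$ and all $\nu\in\Gamma^\tau_i$ from the inputs that it probes. Hence it knows row $i$ of $S_zQ_z$. Adding row $i$ of $B_zQ_z$ gives
\[
Q_z(i\oplus z)=\mu_i(X_{i\oplus z}).
\]
As $z$ varies, these are all the messages $\mu_i(X_1),\ldots,\mu_i(X_n)$. Together with $\Phi(X)$ they determine $Y_i$ linearly.
\end{proof}

Our goal is thus a repair scheme in which $\rho$ is much smaller than $n$, while $\beta$ is only slightly larger than $1/n$.

\section{Repair schemes for every matrix}\label{sec:construction}

\subsection{A toy example}
Suppose for a moment that different copies of the problem may have different matrices, and that each matrix has one extra row $v_0$. In every copy, the advice is the inner product of the input with the extra row.

Consider a copy with input $x$, whose extra row is $v_0$ and whose $i$th row is $v_i$. Pair it with a copy, with input $x'$, in which these two rows are exchanged. User $i$ wants $\ip{v_i}{x}$ and $\ip{v_0}{x'}$, and the advice contains $\ip{v_0}{x}$ and $\ip{v_i}{x'}$. Since
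\[
\ip{v_i}{x}=\ip{v_i}{x+x'}-\ip{v_i}{x'},\qquad
\ip{v_0}{x'}=\ip{v_0}{x+x'}-\ip{v_0}{x},
\]
it is enough that each input sends one symbol for the two copies. If the family of copies is closed under all the exchanges, then the same advice serves every user, each with its own pairing.

The construction below adds three things. It uses $D-1$ extra rows, which shortens the messages by a factor of about $D$. It works on each digit of the row index separately, which allows polynomial subpacketization. Finally, it expresses the fixed matrix $A$ through differences of members of the family.

The ingredients have precedents. Copies are permuted and added in the codes of \cite{TWB13}, and different instances are paired in ergodic alignment \cite{NGJV12}. Repair by alignment appears in \cite{CJM13}, and alignment for linear demands with side information in \cite{YJ24}. Solving all instances of a problem together, and then reducing a given instance to them, is used for secret sharing in \cite{AA18}.

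\subsection{The general construction}
\begin{cnst}\label{cnst}
Let $g\ge D\ge2$ and $k\ge a\ge1$ be integers, and let $n=g^k$. Index the rows $A_u$ of $A$ by $u\in[g]^k$. Let $E$ be a set of $D-1$ extra labels, disjoint from $[g]$, and put
\[
\Sigma=[g]\cup E,\qquad \Omega_0=\{0,1\}^{\Sigma\times[g]},\qquad \Omega=\Omega_0^k,\qquad N=|\Omega|=2^{g(g+D-1)k}.
\]
For $y\in\Sigma^k$ and $\omega=(\omega^1,\ldots,\omega^k)\in\Omega$ define
\[
v_y(\omega)=\sum_{u\in[g]^k}\Big(\prod_{j=1}^k\omega^j_{y_j,u_j}\Big)A_u\in\F^n .
\]
\end{cnst}

We index the $N$ copies by $\Omega$. The input is then a function $X:\Omega\to\F^n$, and $Y_i(\omega)=\ip{A_i}{X(\omega)}$.

The group $\mathrm{Sym}(\Sigma)^k$ acts on $\Sigma^k$ coordinatewise. It acts on $\Omega$ by permuting the rows of each matrix $\omega^j$, that is, $(\pi\omega)^j_{\pi_j(e),u}=\omega^j_{e,u}$. Directly from the definition,
\begin{equation}\label{eq:equiv}
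v_{\pi y}(\pi\omega)=v_y(\omega).
\end{equation}
For each $u\in[g]$ fix a $D$-cycle $\sigma_u$ on the set $\{u\}\cup E$. For $y\in\Sigma^k$ let $R(y)=\{j:y_j\in E\}$. For $J\subseteq[k]\setminus R(y)$, let $G_{y,J}$ be the group of all $\pi$ such that $\pi_j$ is a power of $\sigma_{y_j}$ for $j\in J$, and is the identity for $j\notin J$. Define the trace
\[
T_{y,J}X(\omega)=\sum_{\pi\in G_{y,J}}X(\pi\omega).
\]
It depends on $y$ only through $(y_j)_{j\in J}$, and it acts on each $X_\nu$ separately.

\begin{thm}\label{thm:repair}
With the parameters of Construction \ref{cnst}, every $A\in\F^{n\times n}$ has a $(\rho,\beta)$-repair scheme with subpacketization $N$, where
\[
\rho=4^kD^ag^{k-a},\qquad \beta=8^kD^{a-1-k}.
\]
\end{thm}
\begin{proof}
We first repair the functions
\[
Z_i[X](\omega)=\ip{v_i(\omega)}{X(\omega)},\qquad i\in[g]^k .
\]
Complements of sets are taken in $[k]$. The advice contains, for every $y\in\Sigma^k$ with $|R(y)|\ge a$, the table
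\[
\Phi_y(\omega)=\ip{v_y(\omega)}{T_{y,R(y)^c}X(\omega)},\qquad\omega\in\Omega.
\]
The message from input $\nu$ to user $i$ consists of the functions $T_{i,R^c}X_\nu$, for all $R\subseteq[k]$ with $|R|<a$.

\begin{claim}
$Z_i[X]$ is a linear function of the advice and the messages sent to user $i$.
\end{claim}
\begin{proof}
Fix $i$ and $\omega$. For $\pi\in G_{i,[k]}$, let $\supp\pi$ be the set of $j$ for which $\pi_j$ is not the identity. For $R\subseteq[k]$ put
\[
W_R=\sum_{\pi\in G_{i,[k]}:\ \supp\pi\supseteq R}\ip{v_i(\omega)}{X(\pi\omega)} .
\]
In the sum $\sum_R(-1)^{|R|}W_R$, the coefficient of $\pi$ is $\sum_{R\subseteq\supp\pi}(-1)^{|R|}$, which vanishes unless $\pi$ is the identity. Hence this sum equals $Z_i[X](\omega)$, and it suffices to compute each $W_R$.

Every $\pi$ with $\supp\pi\supseteq R$ factors uniquely into an element of $G_{i,R^c}$ and an element whose support is exactly $R$. Therefore
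\begin{equation}\label{eq:WR}
W_R=\sum_{\pi\in G_{i,[k]}:\ \supp\pi=R}\ip{v_i(\omega)}{T_{i,R^c}X(\pi\omega)} .
\end{equation}
If $|R|<a$, the messages contain $T_{i,R^c}X$, so $W_R$ is known. Suppose that $|R|\ge a$, consider one term of \eqref{eq:WR}, and let $y=\pi i$. A nontrivial power of $\sigma_{i_j}$ moves $i_j$ into $E$. Thus $R(y)=R$, and $y$ agrees with $i$ outside $R$, so $T_{y,R^c}=T_{i,R^c}$. By \eqref{eq:equiv}, $v_i(\omega)=v_y(\pi\omega)$. The term is therefore $\Phi_y(\pi\omega)$, which is part of the advice.
\end{proof}

Next, we count symbols. A given set $R$ with $|R|\ge a$ is equal to $R(y)$ for $(D-1)^{|R|}g^{k-|R|}\le D^ag^{k-a}$ values of $y$. So the advice has at most $2^kD^ag^{k-a}N$ symbols.

The function $T_{i,J}X_\nu$ is constant on the orbits of $G_{i,J}$, so one symbol per orbit describes it. A matrix in $\Omega_0$ that is fixed by a nontrivial power of $\sigma_u$ has two prescribed rows equal, and only a fraction $2^{-g}$ of $\Omega_0$ has this property. By Burnside's lemma, the number of orbits of $\sigma_u$ on $\Omega_0$ is at most
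\[
\frac{|\Omega_0|}{D}\big(1+(D-1)2^{-g}\big)\le\frac{2|\Omega_0|}{D}.
\]
Hence $G_{i,J}$ has at most $(2/D)^{|J|}N$ orbits on $\Omega$. There are at most $2^k$ sets $R$ with $|R|<a$, and each has $|R^c|\ge k-a+1$. So a message has at most $4^kD^{a-1-k}N$ symbols.

It remains to pass from $Z_i$ to $Y_i$. For $\varepsilon\in\{0,1\}^k$, obtain $\omega^{(\varepsilon)}$ from $\omega$ by flipping the bits $\omega^j_{u,u}$, for all $u\in[g]$ and all $j$ with $\varepsilon_j=1$. This is an involution of $\Omega$. Put $X^{(\varepsilon)}(\omega)=X(\omega^{(\varepsilon)})$. Flipping the diagonal of $\omega^j$ changes $\omega^j_{i_j,u_j}$ only when $u_j=i_j$. Consequently
\[
\sum_\varepsilon(-1)^{|\varepsilon|}v_i(\omega^{(\varepsilon)})=\prod_{j=1}^k\big(2\omega^j_{i_j,i_j}-1\big)\cdot A_i=\pm A_i ,
\]
with a sign that depends only on $i$ and $\omega$. Taking the inner product with $X(\omega)$ gives
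\[
Y_i(\omega)=\pm\sum_\varepsilon(-1)^{|\varepsilon|}Z_i[X^{(\varepsilon)}](\omega^{(\varepsilon)}).
\]
Each $X^{(\varepsilon)}_\nu$ is a permutation of the coordinates of $X_\nu$. We may therefore run the scheme above on all $2^k$ inputs $X^{(\varepsilon)}$. This multiplies both counts by $2^k$, as claimed.
\end{proof}

\subsection{Choosing the parameters}
The case $k=a=1$ already gives a strong result, with long blocks.

\begin{cor}\label{cor:long}
Let $n\ge2$ be a power of two and $0<\tau\le1/12$. The pattern $\Gamma^\tau$ is $(104\,n^{1-\tau^2},N)$-universal for some $N\le4^{n^2}$. In particular, for fixed $\epsilon>0$ and large $n$, there is an $(\epsilon n,N)$-universal pattern with sets of size $2^{O_\epsilon(\sqrt{\log n}\log\log n)}$.
\end{cor}
\begin{proof}
Take $k=a=1$, $g=n$ and $D=\lceil n^{1-\tau^2}\rceil$. Then $\rho=4D\le8n^{1-\tau^2}$ and $12\beta n^{2-2\tau^2}=96n^{2-2\tau^2}/D\le96n^{1-\tau^2}$. Apply Proposition \ref{prop:deliver}. For the second statement take $\tau^2=\log(104/\epsilon)/\log n$.
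\end{proof}

Keeping $g$ constant instead makes the blocks polynomial in $n$.

\begin{thm}\label{thm:main}
For every $\eta>0$ there are $\delta,C>0$ such that, for all large $n$, there is a pattern with sets of size at most $n^\eta$ that is $(n^{1-\delta},N)$-universal for every $N\ge n^C$. In particular, for such $N$, no matrix $A\otimes I_N$ over any field is $(n^{1-\delta},n^\eta)$-block-rigid.
\end{thm}
\begin{proof}
Choose $\tau\le1/12$ with $1/\tau$ an integer and $H_2(6\tau)<\eta$. Put
\[
\lambda=\tau^2/2,\qquad g=2^{4/\lambda^2},\qquad D=g^{1-\lambda}.
\]
Both $g$ and $D$ are powers of two that depend only on $\eta$.

First let $n=g^k$, and take $a=\lceil\lambda k\rceil$. Then $2^k=n^{\lambda^2/4}$, and so
\[
\rho=4^kn(D/g)^a\le n^{\lambda^2/2}\cdot n\cdot n^{-\lambda^2}=n^{1-\lambda^2/2}.
\]
Since $a-1<\lambda k$, we also have
\[
\beta n=8^k(g/D)^kD^{a-1}\le n^{3\lambda^2/4+2\lambda}.
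\]
As $2\tau^2=4\lambda$, it follows that
\[
12\beta n^{2-2\tau^2}\le12n^{1+3\lambda^2/4-2\lambda}\le12n^{1-\lambda^2/2}.
\]
By Theorem \ref{thm:repair} and Proposition \ref{prop:deliver}, the pattern $\Gamma^\tau$ is $(13n^{1-\lambda^2/2},N_0)$-universal, where $N_0\le2^{2g^2k}\le n^{2g^2}$. By Observation \ref{obs}, it is $(26n^{1-\lambda^2/2},N)$-universal for all $N\ge N_0$.

For general $n$, pad the matrix and the input with zeros up to the next power of $g$, which is at most $gn$. For large $n$ the theorem follows, with $\delta=\lambda^2/4$ and $C=2g^2+1$.
\end{proof}

\section{Nonlinear schemes over $\Fp$}\label{sec:prime}
We now turn a universal pattern into a scheme for a single copy of the map over $\Fp$. Throughout this section, $n\ge2$ and $\Gamma$ is an $(r,N)$-universal pattern.

\subsection{Matrices with small entries}
Con and Tamo partition $\Fp$ into arithmetic progressions of equal length. Repeating this partition inside each part gives the digits of a number. A combination of digits with small coefficients stays in a progression that is only slightly longer, so little is lost by treating the digits as independent copies.

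\begin{lemma}\label{lem:digits}
Let $A\in\{0,1,\ldots,c\}^{n\times n}$ with $c\ge1$, and let $K\ge(4nc)^N$ be real. There is a function $h$ on the integer vectors $x\in[0,K)^n$, with at most $K^{2r}$ values, such that the integer $(Ax)_i$ is determined by $h(x)$ and $(x_\nu)_{\nu\in\Gamma_i}$.
\end{lemma}
\begin{proof}
Let $b=\lceil K^{1/N}\rceil$, and let $X_\nu\in\{0,\ldots,b-1\}^N$ be the vector of digits of $x_\nu$ in base $b$. The integer vector $Y_i=\sum_\nu A_{i\nu}X_\nu$ determines $(Ax)_i$. Choose a prime $q$ with $ncb<q\le2ncb$. The entries of $Y_i$ lie in $[0,q)$, so it suffices to compute $Y_i$ over $\F_q$. Since $\Gamma$ is universal, this can be done with advice that has at most
\[
q^{rN}\le\big(4ncK^{1/N}\big)^{rN}\le K^{2r}
\]
values.
\end{proof}

\subsection{Arbitrary matrices}
For a general matrix we need a set that grows little under multiplication by each of its $n^2$ entries. We take a sum of many progressions, whose steps are the monomials in these entries. Such sets are familiar from real interference alignment \cite{MGMK14}. We must show that one of them covers $\Fp$ without much waste. As in \cite{CT21}, the tools are a counting argument and the Cauchy--Davenport inequality, which states that $|U+V|\ge\min(p,|U|+|V|-1)$ for nonempty $U,V\subseteq\Fp$.

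Put $L=n^2$, $M=L^L$ and $b=\lceil p^{1/M}\rceil$. Let $\mathcal P(m)$ be the set of polynomials in $L$ variables, of degree less than $L$ in each variable, with coefficients in $\{0,\ldots,m-1\}$. There are $M$ such monomials. Call $\xi\in\Fp^L$ \emph{good} if every element of $\Fp$ equals $P(\xi)$ for some $P\in\mathcal P(6L^2b)$.

\begin{lemma}\label{lem:cover}
If $p\ge6L^2$, then at least two thirds of the points of $\Fp^L$ are good.
\end{lemma}
\begin{proof}
Let $P,P'$ be independent uniform elements of $\mathcal P(b)$, a set of size $b^M\ge p$. For $\xi\in\Fp^L$ let $\kappa(\xi)$ be the probability that $P(\xi)=P'(\xi)$. If $P\ne P'$, then $P-P'$ is nonzero modulo $p$, because $b\le p$, and its degree is at most $L(L-1)$. By the Schwartz--Zippel lemma, the average of $\kappa(\xi)$ over $\xi$ is at most $1/p+L(L-1)/p\le L^2/p$. By Markov's inequality, $\kappa(\xi)\le3L^2/p$ for at least two thirds of the points.

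Fix such a point, and let $U=\{P(\xi):P\in\mathcal P(b)\}$. Then $|U|\ge1/\kappa(\xi)\ge p/(3L^2)$, and so $|U|-1\ge p/(6L^2)$. By the Cauchy--Davenport inequality, the sum of $6L^2$ copies of $U$ is all of $\Fp$. A sum of $6L^2$ members of $\mathcal P(b)$ lies in $\mathcal P(6L^2b)$.
\end{proof}

\begin{prop}\label{prop:transfer}
If $\log p\ge M(N+L^2)\log(4nL)$, then every $A\in\Fp^{n\times n}$ has a scheme with pattern $\Gamma$ whose advice has at most $p^{22r}$ values.
\end{prop}
\begin{proof}
Identify $n\times n$ matrices with points that have $L$ coordinates. By Lemma \ref{lem:cover}, there is a $\xi$ such that both $\xi$ and $A-\xi$ are good. It therefore suffices to compute $\xi x$, for a good $\xi$, using advice with at most $p^{11r}$ values.

Fix a representing polynomial in $\mathcal P(6L^2b)$ for every element of $\Fp$, and let $P_\nu$ be the one that represents $x_\nu$. Denote the variables by $t_{i\nu}$, and consider the integer polynomials
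\[
Q_i=\sum_{\nu=1}^nt_{i\nu}P_\nu .
\]
Modulo $p$ we have $Q_i(\xi)=(\xi x)_i$. The degree of $Q_i$ in each variable is at most $L$, so $Q_i$ is determined by its integer values on the grid $\{0,\ldots,L\}^L$.

A point $z$ of the grid is a matrix with entries at most $L$, and $Q_i(z)$ is the $i$th entry of the product of this matrix with the vector $(P_\nu(z))_\nu$. The entry $P_\nu(z)$ depends only on $x_\nu$. Put $K=p^{2/M}$. The hypothesis says that $p^{1/M}\ge(4nL)^{N+L^2}$, which gives both $K\ge(4nL)^N$ and
\[
0\le P_\nu(z)<6L^2b\cdot M\cdot L^{L(L-1)}\le12L^{L^2+2}p^{1/M}\le K .
\]
Apply Lemma \ref{lem:digits} with $c=L$ at every point $z$, always with the pattern $\Gamma$. User $i$ learns all the values $Q_i(z)$, and hence $(\xi x)_i$. The number of values of the combined advice is at most
\[
K^{2r(L+1)^L}=p^{4r(1+1/L)^L}\le p^{11r}.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:prime}
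For every $\eta>0$ there are $\delta,C>0$ such that the following holds for all large $n$. The map $x\mapsto Ax$ on $\Fp^n$ has an $(n^{1-\delta},n^\eta)$-scheme whenever
\begin{enumerate}
\item $A\in\{0,1\}^{n\times n}$ and $\log p\ge n^C$, or
\item $A\in\Fp^{n\times n}$ is arbitrary and $\log p\ge n^{3n^2}$.
\end{enumerate}
\end{thm}
\begin{proof}
Take the pattern of Theorem \ref{thm:main}, with constants $\delta_0$ and $C_0$, and let $N=\lceil n^{C_0}\rceil$. In the first case put $C=C_0+1$ and apply Lemma \ref{lem:digits} with $c=1$ and $K=p$. In the second case $M=n^{2n^2}$, so Proposition \ref{prop:transfer} applies for large $n$. In both cases the advice has at most $22n^{1-\delta_0}$ symbols, and we take $\delta=\delta_0/2$.
\end{proof}

\section{Lower bounds}\label{sec:lower}
To complete the separations, we recall the standard fact that rigid $0/1$ matrices are abundant over every field. We use the following theorem. A \emph{zero-pattern} of a list of polynomials records which of them vanish at some given point.

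\begin{thm}[\cite{RBG01}]\label{thm:rbg}
Over any field, $m$ polynomials of degree at most $d$ in $v$ variables have at most $\binom{md+v}{v}$ zero-patterns.
\end{thm}

\begin{prop}\label{prop:rigid}
Let $n$ be large and let $\F$ be any field. All but a fraction $2^{-n^2/2}$ of the matrices in $\{0,1\}^{n\times n}$ are $(n/100,n/100)$-rigid over $\F$.
\end{prop}
\begin{proof}
Write a matrix that is not rigid as $FG+S$, where $F$ has $\lfloor n/100\rfloor$ columns and $S$ has at most $n/100$ nonzero entries in each row. There are at most $2^{H_2(0.01)n^2}\le2^{0.09n^2}$ choices for the support of $S$. Once it is fixed, the $n^2$ entries are polynomials of degree at most $2$ in at most $0.03n^2$ variables. By Theorem \ref{thm:rbg}, they have at most $(2.03e/0.03)^{0.03n^2}\le2^{0.23n^2}$ zero-patterns. A $0/1$ matrix is determined by its zero-pattern, so at most $2^{0.32n^2}$ such matrices are not rigid.
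\end{proof}

\begin{cor}\label{cor:false}
Conjecture \ref{conj} is false over every field. Moreover, under the first hypothesis of Theorem \ref{thm:prime}, almost every $0/1$ matrix has an $(n^{1-\delta},n^\eta)$-scheme over $\Fp$, but no $(n/100,n/100)$-scheme with linear advice.
\end{cor}
\begin{proof}
For the first statement, combine Proposition \ref{prop:rigid} with Theorem \ref{thm:main} for any $\eta<1$. For the second, suppose that $A$ has an $(r,s)$-scheme in which $h$ is linear. If $h(x)=0$ and $x$ vanishes on $\Gamma_i$, then user $i$ cannot distinguish $x$ from $0$, so $(Ax)_i=0$. Hence the $i$th row of $A$ is the sum of a vector in the row space of $h$ and a vector supported on $\Gamma_i$. Thus $A$ is not $(r,s)$-rigid, and Proposition \ref{prop:rigid} applies.
\end{proof}

Finally, $\delta$ must tend to zero with $\eta$ in Theorem \ref{thm:prime}. This follows from the usual argument by untouched minors, which does not need linearity.

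\begin{prop}\label{prop:minor}
Suppose that all square submatrices of $A\in\Fp^{n\times n}$ are nonsingular, as is the case for a Cauchy matrix. If $A$ has an $(r,s)$-scheme with integers $r$ and $s$, then $(r+1)(s+1)>n$.
\end{prop}
\begin{proof}
Otherwise, choose $r+1$ users, and $r+1$ inputs that none of them probes. Vary these inputs and set the others to zero. The outputs of the chosen users take $p^{r+1}$ values, although they are determined by advice with at most $p^r$ values.
\end{proof}

\section{Connection to lower bounds for circuits and Turing machines}\label{sec:connection}
Valiant's depth reduction concerns only the graph of a circuit, so it applies to arbitrary gates of fan-in two over any alphabet. It shows that a circuit of size $O(n)$ and depth $O(\log n)$ yields an $(O(n/\log\log n),n^\eta)$-scheme for every fixed $\eta>0$ \cite{Val77,Val92}. By Theorem \ref{thm:prime}, every linear map over a large prime field has a scheme with even shorter advice. Thus this criterion cannot prove a lower bound for any such map, explicit or not, once the gates are allowed to be nonlinear.

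Mittal and Raz \cite{MR21} proposed to obtain a function that is hard for Turing machines by taking many copies of a rigid function on a few bits. Theorem \ref{thm:main} shows that the small function in this plan cannot be linear. It leaves the plan open for nonlinear functions, since our repair scheme relies on adding the inputs of different copies.

These statements are consistent with the known evidence that linear maps are hard. Ko \cite{Ko25} proved a lower bound against nonlinear data structures for random maps over $\F_2$, but there each probe returns one bit. Our results also leave the search for explicit rigid matrices in the ordinary sense untouched. They show that an argument which rules out $(n^{1-\delta},n^\eta)$-schemes for a linear map must use the fact that the symbols are short, or that they are handled as indivisible.

\section{Concluding remarks and open problems}\label{sec:conclusion}
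We showed that every matrix loses its rigidity when its inputs are long words, whether these are vectors or elements of a prime field. A repair scheme reduces the computation of any linear map to one fixed exchange of short messages, and this exchange is not rigid. Over prime fields, arithmetic progressions supply the parts of a symbol that the repair scheme needs. Several questions remain.
\begin{enumerate}
\item Is there a nonlinear function whose many copies are block-rigid? We do not know the answer even for a random quadratic map.
\item What is the best $\delta$ for a given $\eta$? Corollary \ref{cor:long} and Proposition \ref{prop:transfer} give $\delta=\Omega(\eta^2/\log^2(1/\eta))$ for large $p$, whereas Proposition \ref{prop:minor} gives $\delta\le\eta$.
\item How long must the words be? In particular, can the condition on $p$ for arbitrary matrices in Theorem \ref{thm:prime} be relaxed to $\log p\ge n^{O(1)}$?
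\end{enumerate}

\section{Appendix}
\subsection{Proof of Lemma \ref{lem:shift}}
\begin{proof}
For $z=0$ take $B_z=0$, so assume that $z\ne0$. Over every field,
\[
\begin{pmatrix}0&1\\1&0\end{pmatrix}=
\begin{pmatrix}1&1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-1&1\end{pmatrix}
\begin{pmatrix}-1&1\\0&1\end{pmatrix}.
\]
The matrix $\Pi_z$ is a Kronecker product, with the left-hand side in the coordinates where $z_j=1$ and the identity elsewhere. Hence $\Pi_z=M_1M_2M_3$, where $M_t$ has the $t$th triangular factor in the coordinates where $z_j=1$ and the identity elsewhere.

Let $w(u)$ be the number of coordinates $j$ with $u_j=z_j=1$. If $M_t(u,v)\ne0$, then $u$ and $v$ agree outside the support of $z$, and one of them dominates the other coordinatewise. Their Hamming distance is then $|w(u)-w(v)|$.

Call $u$ \emph{typical} if $w(u)$ differs from $|z|/2$ by at most $\tau\ell$. By Hoeffding's inequality, the number of points that are not typical is at most
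\[
2n\,e^{-2\tau^2\ell^2/|z|}\le2n^{1-2\tau^2}.
\]
Obtain $M_t'$ from $M_t$ by setting to zero the rows and columns of these points. Then $M_t-M_t'$ has rank at most $4n^{1-2\tau^2}$, and $M_t'(u,v)\ne0$ only if $u$ and $v$ are at distance at most $2\tau\ell$.

Put $S_z=M_1'M_2'M_3'$. By the triangle inequality, it is supported on pairs at distance at most $6\tau\ell$. Finally,
\[
B_z=\Pi_z-S_z=(M_1-M_1')M_2M_3+M_1'(M_2-M_2')M_3+M_1'M_2'(M_3-M_3')
\]
has rank at most $12n^{1-2\tau^2}$.
\end{proof}
\end{document}
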